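\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\kk}{{\bf k}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ng}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Hilbert Functions of Graded Domains and Arrangements of Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert function, graded domain, Cohen-Macaulay domain, uniform position, Zariski decomposition}
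\subjclass{13D40, 13H10, 14C20, 14N20}

\begin{abstract}
We consider the problem of characterizing the Hilbert functions of standard graded domains. To any system of polynomial equations with integer coefficients we attach a function $H$ which is the Hilbert function of a domain over an algebraically closed field $\kk$ if and only if the system has a solution in $\kk$. The domain can then be taken to be the coordinate ring of a smooth curve. We prove the same statement for the Hilbert functions of points in uniform position and for the $h$-vectors of Cohen-Macaulay domains. In particular, all three classes of functions depend on the characteristic, so none of them has a field-independent description like Macaulay's. This dependence already occurs for curves and points in $\pr^5$.
\end{abstract}

\maketitle

\section*{Introduction}

Macaulay \cite{Ma} described the Hilbert functions of standard graded algebras by a list of inequalities. Geramita, Maroscia and Roberts \cite{GMR} did the same for reduced algebras over an infinite field. Neither answer involves the ground field. It is a long-standing problem to find such a description for domains, for Cohen-Macaulay domains, and for sets of points in uniform position.

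The problem for domains goes back to Stanley \cite{St1,St2}, and the problem for points to the work of Harris on Castelnuovo theory \cite{Ha,HE}. For points in $\pr^2$, and for Cohen-Macaulay domains of codimension two, the answer is given by the sequences of decreasing type \cite{GP,Ha,MR,GM}. In higher codimension there are necessary conditions \cite{HE,St2,BGM}, and there are counterexamples to proposed conditions, such as that of Niesi and Robbiano \cite{NR} to a conjecture of Hibi, and the recent non-unimodal Gorenstein domains of \cite{U}. Migliore \cite{Mi} surveys the problem for points. Roberts and Roitman \cite{RR} showed that the theorem of \cite{GMR} fails over finite fields. We know of no earlier example in which one of the three problems has different answers over two algebraically closed fields.

In this paper we show that none of the three problems has an answer that is independent of the field, because each of them contains the problem of solving arbitrary polynomial equations. Our main result (Theorem \ref{main}) attaches to a system of equations with integer coefficients a single function $H$. If the system has a solution in an infinite perfect field $\kk$, then $H$ is the Hilbert function of a smooth curve over $\kk$. If it has none, then no geometrically integral projective variety over $\kk$ has Hilbert function $H$.

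We then deduce the corresponding statement for points in uniform position and for Cohen-Macaulay domains (Theorem \ref{main2}). It follows that every finite set of primes, and the complement of every such set, is the set of characteristics in which some Hilbert function occurs. The result also has content in characteristic zero. There are Hilbert functions of complex curves that force any prescribed number field into the field of definition, and recognizing the Hilbert functions of varieties over $\mathbb Q$ is at least as hard as Hilbert's tenth problem over $\mathbb Q$.

Our curves lie on the blow-up of $\pr^2$ at points of an arrangement of lines. The equations are encoded in the arrangement by Mn\"ev's theorem \cite{Mn,La}; the idea of blowing up such a configuration to transfer its complexity to other objects is due to Vakil \cite{V}. The main difficulty here is that we must recover the arrangement from \emph{every} variety with the given Hilbert function, however singular. We first place the variety on a surface, using Gotzmann's theorem in the manner of Bigatti, Geramita and Migliore \cite{BGM}. We then read the negative curves of this surface from the second differences of the Hilbert function, using the Zariski chambers of Bauer, K\"uronya and Szemberg \cite{BKS}.

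There are five sections. Section 1 collects what we need about Hilbert functions and surfaces. In Section 2 we construct the curves and compute their Hilbert functions. In Section 3 we recover the arrangement and prove the main theorem. Section 4 treats points and Cohen-Macaulay domains. In the last section we apply the results to some particular equations.

\section{Preliminaries}

In this section we fix our notation and prove three general lemmas.

Throughout, $\kk$ is an infinite perfect field and $R$ is a standard graded polynomial ring over $\kk$. The Hilbert function of $A=R/I$ is $H_A(t)=\dim_\kk A_t$. We call $A$ a {\it geometric domain} if $A\otimes_\kk\overline\kk$ is a domain. A finite set of points $Z$ is in {\it uniform position} if $H_{Z'}=\min\{H_Z,|Z'|\}$ for every subset $Z'$. We use Macaulay's bound and Gotzmann's persistence and regularity theorems as in \cite[Chapter 4]{BH}, and Bertini's theorems as in \cite{J}.

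The first lemma is a variant of an argument in \cite{BGM}.

\begin{lemma}\label{truncate}
Let $\psi$ be the Hilbert function of a standard graded algebra. There is an integer $\beta=\beta(\psi)$ with the following property, over any algebraically closed field. Suppose that $H_{R/I}(t)=\psi(t)$ for $t\le\beta$, and let $J$ be generated by the forms of $I$ of degree at most $\beta$. Then $H_{R/J}=\psi$. Moreover, $J$ is prime if $I$ is prime, or if $I$ is the ideal of more than $\beta\psi(\beta)$ points in uniform position.
\end{lemma}

\begin{proof}
We may assume that $R$ has $\psi(1)$ variables. Choose $t_0$ so that $\psi$ attains Macaulay's bound in all degrees $t\ge t_0$, and take $\beta>t_0$. By the persistence theorem, the forms of $I$ of degree at most $t_0$ generate an ideal whose quotient has Hilbert function $\psi$. This ideal is therefore $J$.

By \cite[Theorem 2.10]{DS}, the number of minimal primes of $J$ and the degrees of their generators are bounded in terms of $\psi(1)$ and $t_0$ only. Take $\beta$ larger than this bound. It is now enough to find a minimal prime $\wp$ of $J$ with $\wp_t\subseteq I_t$ for $t\le\beta$, since then $\wp=J$. This is clear if $I$ is prime. If $I=I_Z$, some $\wp$ vanishes on a subset $Z'$ of more than $\psi(\beta)$ points, and $(I_{Z'})_t=I_t$ for $t\le\beta$ by uniform position.
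\end{proof}

\begin{definition}
An {\it arrangement type} $\M$ consists of an integer $s\ge3$ and proper subsets $T_1,\ldots,T_b$ of $\{1,\ldots,s\}$, each with at least two elements, such that every pair lies in exactly one $T_l$. A {\it realization} of $\M$ over $\kk$ is a list of distinct lines $L_1,\ldots,L_s$ in $\pr^2_\kk$, three of which are concurrent if and only if their indices lie in a common $T_l$.
\end{definition}

Thus $\M$ is a simple matroid of rank three. By Lafforgue's form of Mn\"ev's theorem \cite[Th\'eor\`eme I.14]{La}, for any affine scheme $V$ of finite type over $\mathbb Z$, some open subscheme of some $V\times\mathbb A^n$ surjects onto $V$ and is isomorphic to the space of realizations of a rank three matroid, up to projective equivalence. We need only the following consequence.

\begin{theorem}[\cite{Mn,La}]\label{mnev}
For every finite system of polynomial equations with integer coefficients there is an arrangement type which has a realization over an infinite field $\kk$ if and only if the system has a solution in $\kk$.
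\end{theorem}

For the rest of this section $S$ is a smooth projective surface over an algebraically closed field, with canonical class $K$ and Picard number $\rho$. Curves on $S$ are reduced and irreducible. If $\Ng$ is a set of curves with negative definite intersection matrix, then $\pi_\Ng$ denotes the orthogonal projection onto its span. On that span we write $\langle x,y\rangle=-x\cdot y$ and $\|x\|^2=-x^2$.

We recall some facts about Zariski decomposition, all valid in any characteristic (see \cite[Chapter 14]{Bad} and \cite{Bau,BKS}). A big $\mathbb R$-divisor can be written as $D=P+N$, where $P$ is nef, $N$ is effective with negative definite support, and $P$ is orthogonal to this support. If $P'$ is nef and $D-P'$ is effective, then so is $P-P'$. Adding to $D$ an effective combination of components of $N$ changes neither $P$ nor, for integral divisors, $h^0$. We set $\vol(D)=P^2$, and $\vol(D)=0$ if $D$ is not big. Adding an effective divisor does not decrease the volume.

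Let $L$ be effective and let $\Lambda$ be nef and big. For $t>0$, let $\Ng(t)$ be the set of components of the negative part of $L+t\Lambda$. These sets decrease as $t$ increases. The function $v(t)=\vol(L+t\Lambda)$ is $C^1$ and piecewise quadratic for $t>0$, with $v''=2\lambda$, where
\[
\lambda(t)=\Lambda^2+\|\pi_{\Ng(t)}\Lambda\|^2 .
\]
So $v$ is convex and $\lambda$ is non-increasing. Writing $\Delta^2_hv(t)=v(t+h)-2v(t)+v(t-h)$, we obtain
\begin{equation}\label{second}
\Delta^2_hv(\tau+h)\le 2h^2\lambda(\tau)\le\Delta^2_hv(\tau-h)\qquad\text{for }\tau>2h>0 .
\end{equation}

We shall need a comparison of $h^0$ with the volume that is uniform in $S$.

\begin{lemma}\label{volume}
Suppose that $\Lambda$ is nef and big and that $|\Lambda|$ contains a reduced irreducible curve. There is an integer $c\ge2$, depending only on $\Lambda^2$, $K\cdot\Lambda$, $K^2$, $\chi(\Oo_S)$ and $\rho$, such that for every divisor $D$
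\[
\vol(D-c\Lambda)\le 2h^0(D)\le\vol(D+2\Lambda).
\]
\end{lemma}

\begin{proof}
Suppose that $h^0(D)>0$, and let $M$ be the moving part of $|D|$. Restriction to a curve in $|\Lambda|$ gives
\[
h^0(D)-h^0(D-\Lambda)\le h^0(M)-h^0(M-\Lambda)\le M\cdot\Lambda+1 .
\]
The positive part $P$ of $D+\Lambda$ satisfies $P\ge M+\Lambda$, so
\[
\vol(D+2\Lambda)\ge(P+\Lambda)^2\ge\vol(D+\Lambda)+2(M\cdot\Lambda+1).
\]
Combining these inequalities and summing over $D,D-\Lambda,\ldots$ gives the upper bound.

For the lower bound, Riemann-Roch provides $c_0\ge1$, depending only on the listed numbers, such that $c_0\Lambda+K$ and $c_0\Lambda-K$ are effective. Let $D$ be big with positive part $P_0$, let $c_1>c_0$, and let $P+N$ be the Zariski decomposition of $D+c_1\Lambda$. Let $\Phi=\sum\phi_iC_i$ be the fractional part of $N$. By adjunction,
\[
\Phi\cdot(K+\Phi)\ge\sum\phi_i(C_i^2+K\cdot C_i)\ge-2\rho .
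\]
The divisor $P+\Phi$ is integral and $h^2(K+P+\Phi)=0$. Hence
\[
2h^0(D+(c_0+c_1)\Lambda)\ge2\chi(K+P+\Phi)\ge P^2+K\cdot P-2\rho+2\chi(\Oo_S).
\]
Since $P\ge P_0+c_1\Lambda$, we have $P^2\ge P_0^2+c_1P\cdot\Lambda$ and $P\cdot\Lambda\ge c_1$. Also $K\cdot P\ge-c_0P\cdot\Lambda$. So the right side is at least $\vol(D)$ once $c_1(c_1-c_0)\ge2\rho-2\chi(\Oo_S)$. Take $c=c_0+c_1$.
\end{proof}

\begin{lemma}\label{adjoint}
If $\Lambda$ is a nef and big divisor, then $\Lambda\cdot(K+\Lambda)\ge-2$. If no $(-1)$-curve is orthogonal to $\Lambda$, then $K+\Lambda$ is nef, or $S=\pr^2$, or $S$ is a $\pr^1$-bundle over a curve of genus $q$ and $\Lambda\cdot(K+\Lambda)=2q-2$.
\end{lemma}

\begin{proof}
If $K+\Lambda$ is not nef, Mori's cone theorem \cite{Mo} gives an extremal curve on which it is negative. This is a $(-1)$-curve orthogonal to $\Lambda$, a line in $\pr^2$, or a fibre of a $\pr^1$-bundle on which $\Lambda$ has degree one. The second statement follows. The first follows from it, because contracting a $(-1)$-curve orthogonal to $\Lambda$ does not change $\Lambda\cdot(K+\Lambda)$.
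\end{proof}

\section{The Hilbert Function Attached to an Arrangement}

In this section we fix an arrangement type $\M$ that has a realization over some field. From any realization we construct a smooth curve, and we show that its Hilbert function depends only on $\M$.

We begin by choosing some integers. Let $\one_l$ be the indicator column vector of $T_l$, let $\one$ be the all-ones vector, and set $B_i=\sum_{l\le i}\one_l\one_l^T$ for $0\le i\le b$. The row sums of $B_i$ are less than $2s$. By a {\it chain matrix} we mean an $s\times s$ matrix with entries
\[
\min\{x_j,x_l\}-x_jx_l/h,
\]
where $h\in\{2,3,\ldots,\infty\}$ and the $x_j$ are integers with $0\le x_j<h$. Given integers $n_1,\ldots,n_s$, put
\[
Q=\operatorname{diag}(n_1,\ldots,n_s),\qquad\Psi(B)=\one^T(Q-B)^{-1}\one,\qquad r=\sum_j(n_j+1)-\sum_l(|T_l|-1).
\]

\begin{lemma}\label{choice}
The integers $n_j$ can be chosen so that
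\begin{enumerate}
\item[$(i)$] $n_j\ge(5b+3)s$ for all $j$;
\item[$(ii)$] $\sum_{l\in U}n_j/n_l\notin\mathbb Z$ for all $j$ and all nonempty $U\subseteq\{1,\ldots,j-1\}$;
\item[$(iii)$] $\Psi(B_b)\le1$ and $\Psi(B_b)-\Psi(0)<1/r$;
\item[$(iv)$] if $B$ is a sum of chain matrices, $Q-B$ is positive definite, and $\Psi(B)=\Psi(B_i)$, then every entry of $B-B_i$ has absolute value less than $1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take algebraically independent positive reals $\theta_1,\ldots,\theta_s$, and set $n_j=\lfloor\omega/\theta_j\rfloor$ with $\omega\to\infty$. Then $(i)$ and $(ii)$ hold for large $\omega$. Let $u=Q^{-1}\one$. If $B$ is symmetric with non-negative entries and $Q-B$ is positive definite, the geometric series gives
\[
\Psi(B)-\Psi(0)=u^TBu+u^TBQ^{-1}Bu+\cdots,
\]
and all the terms are non-negative. Since $r=O(\omega)$, this proves $(iii)$.

Suppose that $(iv)$ fails for a fixed $i$ along a sequence $\omega\to\infty$. The expansion shows that $u^TBu=O(\omega^{-2})$, so the matrices $B$ are bounded. After passing to a subsequence they converge to a symmetric matrix $B_\infty\ne B_i$, and the expansion gives $\theta^TB_\infty\theta=\theta^TB_i\theta$. This is a contradiction if $B_\infty$ is rational.

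A diagonal entry of a chain matrix is at least $\frac12\min\{x_j,h-x_j\}$. Hence the number of nonzero summands of $B$ is bounded. Passing to a subsequence again, we may assume that each summand is either constant, or has $h\to\infty$ with one of $x_j$, $h-x_j$ constant for every $j$. In the latter case its entries tend to integers. So $B_\infty$ is rational.
\end{proof}

Fix such $n_1,\ldots,n_s$, and set $n_0=1$.

\begin{convention}
We shall choose three more integers $a$, $\nu$ and $m$, in this order. Each is taken large in terms of $\M$ and the earlier choices. None of the finitely many lower bounds that we impose depends on the field, on a realization, or on the algebra considered in Section 3.
\end{convention}

Let $L_1,\ldots,L_s$ be a realization over $\kk$, and let $o$ be a general point of $\pr^2_\kk$. Mark the $b$ intersection points of the lines, and then mark general points of each $L_j$ until it carries $n_j+1$ marked points. There are $r$ marked points, no two of them collinear with $o$. Let $Y$ be the blow-up of $\pr^2$ at $o$ and the marked points.

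Let $C_0$ be the exceptional curve over $o$, let $C_j$ be the strict transform of $L_j$, and let $E_l$ be the exceptional curve over the point corresponding to $T_l$. The lines through $o$ give a ruling of $Y$ with fibre class $F$, and $C_0,\ldots,C_s$ are disjoint sections with $C_j^2=-n_j$. Set
\[
\Lambda=aF-K,\qquad d=\Lambda^2=4a+8-r,\qquad\psi_0(t)=\chi(t\Lambda).
\]
Then $\Lambda\cdot(K+\Lambda)=2a$, $\Lambda\cdot C_j=a+2-n_j$, and $\Lambda\cdot E_l=1$.

\begin{lemma}\label{embedding}
The divisor $\Lambda$ is very ample, $H^1(t\Lambda)=0$ for $t\ge0$, and the embedded surface $Y$ has Hilbert function $\psi_0$.
\end{lemma}

\begin{proof}
The divisor $-K$ embeds each fibre as a plane conic. On the blow-up $\mathbb F_1$ of $\pr^2$ at $o$, the marked points lie in distinct fibres, so they impose independent conditions on $|(a-2)F-K_{\mathbb F_1}|$ when $a>r$. Thus $H^1(\Lambda-2F)=0$. So the direct image of $\Oo_Y(\Lambda)$ on $\pr^1$ is a sum of line bundles of positive degree, and $\Lambda$ is very ample. A smooth hyperplane section has genus $a+1$ and degree $d\ge2(a+1)+1$, so it is nonspecial and projectively normal \cite{Mu}. Since $H^1(\Oo_Y)=0$, the remaining statements follow by restriction to this section.
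\end{proof}

Put $w=s+b$, and write $\Gamma_0,\ldots,\Gamma_w$ for the curves $C_0,\ldots,C_s,E_1,\ldots,E_b$. Their intersection matrix is negative definite because $Q-B_b$ is positive definite. Let $F_i$ be the projection of $F$ orthogonal to $\Gamma_0,\ldots,\Gamma_i$. Then $F_i-F$ is a combination of these curves with positive rational coefficients, and
\begin{equation}\label{Fsquare}
F_{s+i}^2=1+\Psi(B_i)\qquad\text{for }0\le i\le b.
\end{equation}
We take $a+2$ to be a multiple of the denominators of all these coefficients. For $0\le i\le w$, define the divisors
\begin{align*}
G_i&=\Lambda+(a+2)(F_i-F)-\sum_{j=0}^{\min\{i,s\}}C_j-\sum_{l=1}^{i-s}(|T_l|-1)E_l,\\
Z_i&=\sum_{j=1}^{\min\{i,s\}}C_j+\sum_{l=1}^{i-s}|T_l|E_l .
\end{align*}
Set $G_{-1}=\Lambda$ and $Z_{-1}=0$. Because $a$ is large, $G_i-\Lambda-Z_i$ is effective and supported on $\Gamma_0,\ldots,\Gamma_i$.

For $j\le i$ one computes that $G_i\cdot\Gamma_j=0$, unless $i>s$ and $1\le j\le s$. In that case $1-s\le G_i\cdot C_j\le0$, and $G_w\cdot C_j=1-s$. Moreover
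\begin{equation}\label{Gsquare}
G_i^2=d+\sum_{j=0}^i\frac{(a+2-n_j)^2}{n_j}\quad(i\le s),\qquad G_i^2=a^2F_i^2+O(a)\quad(i>s).
\end{equation}

Let $h_i=\nu$ for $0\le i\le s$, and $h_i=1$ for $i>s$. Cut the positive integers, from left to right, into intervals $I_w,I_{w-1},\ldots,I_0,I_{-1}$, where $I_i$ has $5h_i$ elements for $i\ge0$. Define $i(t)$ by $t\in I_{i(t)}$, and set
\[
L=\sum_{u\ge1}(G_{i(u)}-\Lambda),\qquad D_t=\sum_{u=1}^tG_{i(u)},\qquad M_t=D_t-Z_{i(t)} .
\]
Finally, let $\varphi(t)=\chi(M_t)$ for $t\ge1$, let $\varphi(0)=1$, and let $\varphi(t)=0$ for $t<0$. By Riemann-Roch, $\varphi$ does not depend on the field or the realization. On $I_i$ it is a quadratic polynomial with leading coefficient $G_i^2/2$.

We compute $h^0(L+t\Lambda)$ by removing one curve at a time, a method familiar from the study of fat points (compare \cite[Theorem 2.2]{GVT} and \cite{CHT}).

\begin{proposition}\label{sections}
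For every integer $t$ we have $h^0(Y,L+t\Lambda)=\varphi(t)$.
\end{proposition}

\begin{proof}
Let $N$ be effective with negative definite support, and let $D$ have degree at most $0$ on each component of $N$. Then $h^0(D+N)=h^0(D)$. Indeed, if $N\ne0$, some component has negative intersection with $N$, and so is a fixed component of $D+N$; now use induction.

Taking $D=t\Lambda$ settles the case $t\le0$. For $t\ge1$, taking $D=D_t$ gives $h^0(L+t\Lambda)=h^0(D_t)$. Each $C_j$ in $Z_{i(t)}$ has $D_t\cdot C_j\le G_w\cdot C_j<0$, so it can be removed. After this, each $E_l$ in $Z_{i(t)}$ has degree $-|T_l|$, so it can be removed $|T_l|$ times. Thus $h^0(L+t\Lambda)=h^0(M_t)$.

Write $M_t=t\Lambda+Z$, where $Z$ is effective and supported on the $\Gamma_i$. Since $H^1(t\Lambda)=0$ and $H^2(M_t)=0$, it remains to show that $H^1(\Oo_Z(M_t))=0$.

\noindent{\it Claim.} $M_t\cdot C_0\ge0$, $M_t\cdot E_l\ge0$, and $M_t\cdot C_j\ge s$ for $j\ge1$.

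\noindent{\it Proof of the Claim.} Let $\Gamma_j$ be $C_0$ or some $E_l$. Both $G_i$ and $G_i-Z_i$ have degree $0$ on $\Gamma_j$ if $i\ge j$, and degree at least $\Lambda\cdot\Gamma_j$ if $i<j$. This gives the first two inequalities.

Now let $1\le j\le s$. We have $G_{i(u)}\cdot C_j\ge-s$ for $u\le5b$, and $G_{i(u)}\cdot C_j\ge0$ for $u>5b$. If $j\le i(t)$, then $-Z_{i(t)}\cdot C_j\ge n_j-2s$. If $j>i(t)$, then $Z_{i(t)}\cdot C_j=0$ and $G_{i(t)}\cdot C_j=a+2-n_j\ge n_j$. In both cases $M_t\cdot C_j\ge n_j-(5b+2)s\ge s$.\hfill$\diamond$

Consider
\[
\Theta=C_0+\sum_{j=1}^s\Bigl(C_j+\sum_{T_l\ni j}E_l\Bigr).
\]
It has degree at most $0$ on every $\Gamma_i$, and $Z\le n\Theta$ for some $n$. List the components of $\Theta$ in the order shown, and repeat the list $n$ times. Let $\Gamma$ be a term of this list and $Z'$ the sum of the terms before it. Then $Z'\cdot\Gamma$ is at most $0$, $j-1$ or $1$, according as $\Gamma$ is $C_0$, $C_j$ or some $E_l$. By the Claim, $(M_t-Z')\cdot\Gamma\ge-1$. The sheaves $\Oo_\Gamma(M_t-Z')$ are the quotients of a filtration of $\Oo_{n\Theta}(M_t)$, and none of them has $H^1$. Hence $H^1(\Oo_{n\Theta}(M_t))=0$, and the same holds for its quotient $\Oo_Z(M_t)$.
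\end{proof}

Let $\mathcal H$ be the set of Hilbert functions of projective schemes, over all fields, with Hilbert polynomial $\psi_0$. It is finite by the regularity theorem, and it contains $\psi_0$. Choose $m$ so that every $\psi\in\mathcal H$ satisfies $m>\beta(\psi)$ and agrees with $\psi_0$ for $t\ge m$. We also require that $m\Lambda-L$ be very ample on every $Y$. This is possible because the surfaces $Y$ form a family over a scheme of finite type over $\mathbb Z$, on which $\Lambda$ is relatively ample. For $\psi\in\mathcal H$, set
\[
H_\psi(t)=\psi(t)-\varphi(t-m).
\]

\begin{corollary}\label{curves}
If $\M$ has a realization over $\kk$, then $H_{\psi_0}$ is the Hilbert function of a smooth geometrically irreducible curve over $\kk$. For some $\psi\in\mathcal H$, the function $H_\psi$ is the Hilbert function of such a curve in $\pr^5_\kk$.
\end{corollary}

\begin{proof}
Let $X$ be a general member of $|m\Lambda-L|$. Then $(I_X/I_Y)_t=H^0(L+(t-m)\Lambda)$, so $H_X=H_{\psi_0}$. Next, project $Y$ isomorphically into $\pr^5$, and let $\psi$ be the Hilbert function of the image. The forms of degree $t\ge m$ still cut out all of $H^0(t\Lambda)$, while $\varphi(t-m)=0$ for $t<m$. So the image of $X$ has Hilbert function $H_\psi$.
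\end{proof}

\section{Recovering the Arrangement from the Hilbert Function}

In this section we suppose that $A=R/I$ is a geometric domain over $\kk$ with $H_A=H_\psi$ for some $\psi\in\mathcal H$. Our goal is to construct a realization of $\M$ over $\kk$. We work over $\overline\kk$ until the last step.

The function $H_\psi$ has the Hilbert polynomial of a curve, so $I$ defines a curve $X'$. By Lemma \ref{truncate}, the forms of low degree in $I$ generate a prime ideal $J$ such that $A'=R/J$ has Hilbert function $\psi$. Thus $X'$ lies on an integral surface $Y'$ of degree $d$, and $\dim(I/J)_{m+t}=\varphi(t)$.

Let $S$ be the minimal resolution of the normalization of $Y'$. From now on $K$ and $\Lambda$ denote the canonical class of $S$ and the pull-back of the hyperplane class. No $(-1)$-curve is orthogonal to $\Lambda$, and a general member of $|\Lambda|$ is reduced and irreducible. Let $\widetilde X$ be the sum of the curves of $S$ that map onto $X'$, and put $L'=m\Lambda-\widetilde X$. Inside $H^0(S,(m+t)\Lambda)$ we have
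\begin{equation}\label{ideal}
(I/J)_{m+t}=A'_{m+t}\cap H^0(S,L'+t\Lambda).
\end{equation}
In particular $L'$ is effective, since $\varphi(0)=1$.

Define $v(t)$, $\lambda(t)$ and $\Ng(t)$ from $L'+t\Lambda$ as in Section 1. For $0\le i\le w$ choose an integer $\tau_i$ with $\tau_i\pm2h_i\in I_i$, and write $\Ng_i=\Ng(\tau_i)$ and $\pi_i=\pi_{\Ng_i}$. Then $\Ng_0\subseteq\cdots\subseteq\Ng_w$.

\begin{lemma}\label{coarse}
The surface $S$ is birationally ruled, and $\Lambda\cdot(K+\Lambda)=2(a-\delta)$ for an integer $\delta\ge0$. For $0\le i\le s$,
\begin{equation}\label{approx}
\Bigl|\,\|\pi_i\Lambda\|^2-\sum_{j=0}^i\frac{(a+2-n_j)^2}{n_j}\Bigr|<\frac1a .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lambda$ comes from an ample divisor on the normalization, $h^0(t\Lambda)=\chi(S,t\Lambda)+O(1)$ for $t\gg0$. This is at least $\psi_0(t)$, and comparing linear terms gives $\delta\ge0$. Hence $K\cdot\Lambda<0$, and $S$ is birationally ruled over a curve of some genus $q$.

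By Lemma \ref{adjoint}, $\delta\le a+1$. If $K+\Lambda$ is nef, then $K^2\ge-d$; otherwise $S$ is $\pr^2$ or a $\pr^1$-bundle with $q\le a+1$. Also $K^2\le9$, $\chi(\Oo_S)=1-q$, and $\rho=10-8q-K^2$. So the constant of Lemma \ref{volume} is bounded in terms of $a$.

A general projection maps $Y'$ birationally onto a surface of degree $d$ in $\pr^3$. A partial derivative of its equation is a nonzero form of degree $d-1$ that multiplies the integral closure $\bigoplus_tH^0(S,t\Lambda)$ into $A'$. With \eqref{ideal} this gives
\[
h^0(L'+(t-d+1)\Lambda)\le\varphi(t)\le h^0(L'+t\Lambda).
\]
By Lemma \ref{volume}, there is an integer $c$, depending only on $a$, with $2\varphi(t-c)\le v(t)\le2\varphi(t+c)$ for all integers $t$. For $t=O(\nu)$ we have $\varphi(t+1)-\varphi(t)=O(\nu)$, where the constants depend on $a$ but not on $\nu$. Thus $v(t)=2\varphi(t)+O(\nu)$ for $t\in I_i$. Now \eqref{second} with $h=\nu$ gives $\lambda(\tau_i)=G_i^2+O(1/\nu)$. Since $\nu$ is large, \eqref{approx} follows from \eqref{Gsquare}.
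\end{proof}

We next show that $S$ is a conic bundle. This is an instance of the principle that a curve of large self-intersection relative to its genus forces a ruling of low degree \cite{Har}.

\begin{lemma}\label{conic}
The surface $S$ is obtained from a $\pr^1$-bundle over a curve of genus $q$ by $r-4\delta-8q$ blow-ups. If $F$ is the class of a fibre, then $\Lambda\equiv(a-\delta)F-K$.
\end{lemma}

\begin{proof}
By \eqref{approx} we have $\emptyset\ne\Ng_0\subsetneq\Ng_1$. So $\rho\ge3$ and $K^2\le7$, and $W=K+\Lambda$ is nef by Lemma \ref{adjoint}. We compute
\[
0\le W^2=K^2+r-8-4\delta<r-4\delta .
\]
Hence $W\cdot(K+W)=2W^2-2(a-\delta)<-2$ for $a\ge2r$. By Lemma \ref{adjoint}, $W$ is not big. Therefore $W^2=0$, $K^2=8-r+4\delta$, and $K\cdot W=-2(a-\delta)<0$.

Contract $(-1)$-curves orthogonal to $W$ until none is left. On the resulting surface $(K+nW)^2<0$ for large $n$, so there is an extremal curve with $(K+nW)\cdot C<0$. It is orthogonal to $W$, because $-K\cdot C\le3$. It must then be a fibre of a $\pr^1$-bundle. By the Hodge index theorem $W$ is numerically a multiple of $F$, and the value of $K\cdot W$ shows that $W\equiv(a-\delta)F$. The number of blow-ups is $8-8q-K^2$.
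\end{proof}

Let $C$ be a curve on $S$ with $n=-C^2>0$, and let $e=F\cdot C$. By adjunction, $n\le K\cdot C+2$. We record three consequences.

\begin{enumerate}
\item[(a)] If $e=0$, then $K\cdot C=-\Lambda\cdot C\le0$. So $C$ is a $(-1)$-curve or a $(-2)$-curve, and $\Lambda\cdot C\le1$.
\item[(b)] If $e\ge2$, then $n\le re$ and $K\cdot C\le re$. Indeed, $2C+eK$ is orthogonal to $F$, so its square is at most $0$. Since $K^2\ge-r$, this gives $(e-1)K\cdot C\le2+re^2/4$, and hence $K\cdot C\le2+re/2$.
\item[(c)] If $e=1$ and $n>r$, then every other negative curve lies in a fibre. Indeed, let $C'\ne C$ have $e'=F\cdot C'>0$. The class $C'-e'C$ is orthogonal to $F$, and has degree between $-e'$ and $e'$ on the total transform of each exceptional curve. So its square is at least $-re'^2$, and $C'^2\ge(n-r)e'^2>0$.
\end{enumerate}

For a negative definite set $\Ng$, consider the polynomial
\[
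f_\Ng(z)=\|\pi_\Ng((z-\delta)F-K)\|^2 .
\]
Its value at $a$ is $\|\pi_\Ng\Lambda\|^2$, and its coefficient of $z^2$ is $\|\pi_\Ng F\|^2$.

\begin{lemma}\label{finite}
If $a^2\le\|\pi_\Ng\Lambda\|^2\le3a^2$, then $f_\Ng$ belongs to a finite set of polynomials that depends only on $r$.
\end{lemma}

\begin{proof}
We have $|\Ng|\le r+1$ and $\delta,q\le r/4$. It is enough to bound $e$, $n$ and $|K\cdot C|$ for $C\in\Ng$ in terms of $r$, since negative definiteness then bounds the remaining intersection numbers. For $e=0$ this is (a).

If $e\ge2$, then (b) gives $\Lambda\cdot C\ge(a-2r)e\ge ae/2$. Thus
\[
3a^2\ge(\Lambda\cdot C)^2/n\ge a^2e/4r,
\]
and $e\le12r$. Now use (b) and adjunction.

If $e=1$, then $K\cdot C=n-2+2q$, and we only have to bound $n$. Suppose that $n>r$. By (c), the set $\V=\Ng\setminus\{C\}$ lies in fibres. Both $\Lambda$ and $C$ have degree $0$ or $1$ on its members, so $\|\pi_\V\Lambda\|^2$ and $\|\pi_\V C\|^2$ are at most a constant $c$ depending on $r$. Since $0\le\Lambda\cdot C\le a+1$, for $n>c$ we get
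\[
a^2\le\|\pi_\Ng\Lambda\|^2\le c+\frac{(a+1+c)^2}{n-c}.
\]
As $a$ is large, $n\le c+2$.
\end{proof}

We can now find the lines.

\begin{lemma}\label{lines}
We have $\delta=q=0$. There are disjoint sections $C'_0,\ldots,C'_s$ with $C_j'^2=-n_j$ such that, for each $i\le s$, the members of $\Ng_i$ not contained in fibres are $C'_0,\ldots,C'_i$.
\end{lemma}

\begin{proof}
By \eqref{approx} and Lemma \ref{choice}$(iii)$, Lemma \ref{finite} applies to $\Ng_0,\ldots,\Ng_s$. Two distinct polynomials from a fixed finite set differ by more than $1/a$ at a large integer $a$. Hence
\begin{equation}\label{exact}
f_{\Ng_i}(z)=\sum_{j=0}^i\frac{(z+2-n_j)^2}{n_j}\qquad\text{for }0\le i\le s .
\end{equation}

Since $\|\pi_0F\|^2=1$, some $C\in\Ng_0$ has $e\ge1$. For all real $z$,
\[
\bigl((z-\delta)e-K\cdot C\bigr)^2/n\le f_{\Ng_0}(z)=(z+1)^2 .
\]
Thus $K\cdot C=-(1+\delta)e$ and $e^2\le n=2-(1+\delta)e-2p_a(C)$. This forces $e=n=1$ and $\delta=p_a(C)=0$. So $C'_0=C$ is a rational section, and $q=0$.

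Suppose that $1\le j\le s$ and that $C'_0,\ldots,C'_{j-1}$ have been found. The projection of $zF-K$ onto their span accounts for the first $j$ terms of \eqref{exact}. For another curve $C\in\Ng_j$, put $x_l=C\cdot C'_l\ge0$, and let
\[
C^*=C+\sum_{l<j}\frac{x_l}{n_l}C'_l,\qquad e^*=F\cdot C^*=e+\sum_{l<j}\frac{x_l}{n_l}.
\]
Then $C^*$ is orthogonal to these sections, and $\|C^*\|^2\le n$. By \eqref{exact} we can choose $C$ with $e^*>0$, and
\[
(ze^*-K\cdot C^*)^2/\|C^*\|^2\le(z+2-n_j)^2/n_j\qquad\text{for all }z.
\]
Therefore $K\cdot C^*=(n_j-2)e^*$ and $n_je^{*2}\le n$. Since $(K+2F)\cdot C'_l=n_l$, the first relation says that
\begin{equation}\label{degree}
K\cdot C+2e+\sum_{l<j}x_l=n_je^* .
\end{equation}

Suppose that $e=0$. Then $n\le2$, so $e^*<1$ and $x_0=0$. Each $x_l$ is $0$ or $1$, and \eqref{degree} contradicts Lemma \ref{choice}$(ii)$. So $e\ge1$. Now $n\le K\cdot C+2$ and \eqref{degree} give
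\[
0\le n_je^*(e^*-1)\le2-2e-\sum x_l .
\]
Hence $e=1$, all the $x_l$ vanish, and $K\cdot C=n_j-2$. We set $C'_j=C$.

Finally, $C'_0,\ldots,C'_i$ account for all of $\|\pi_iF\|^2=\sum_{j\le i}1/n_j$. So any other curve of $\Ng_i$ has $e^*=0$ with respect to these sections, and hence $e=0$.
\end{proof}

Contracting the fibre components that do not meet $C'_0$, and then $C'_0$ itself, gives a birational morphism $g:S\to\pr^2$. The pull-back of a line is $\ell=F+C'_0$. Since $\ell\cdot C'_j=1$ for $j\ge1$, the curves $L'_j=g(C'_j)$ are distinct lines.

The short intervals $I_{s+1},\ldots,I_w$ will tell us how these lines meet. To use them we need a sharper form of Lemma \ref{coarse}.

\begin{lemma}\label{fine}
For $0\le i\le b$ we have $\|\pi_{s+i}F\|^2=1+\Psi(B_i)$.
\end{lemma}

\begin{proof}
The case $i=0$ is contained in \eqref{exact}. The surface $S$ is rational, and a general curve of $|\Lambda|$ has arithmetic genus $a+1$ and degree $d>2a$. Restricting to it shows that $H^1(S,t\Lambda)=0$ for $t\ge0$. Thus $h^0(S,t\Lambda)=\psi_0(t)=\dim A'_t$ for $t\ge m$. By \eqref{ideal}, $\varphi(t)=h^0(L'+t\Lambda)$ for $t\ge0$.

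Apply Lemma \ref{volume} to $\ell$ in place of $\Lambda$. The constant $c$ now depends only on $r$. Put $\epsilon=2c/a<1$. The class $\epsilon\Lambda-cF=\epsilon(\frac a2F-K)$ is big, since it has positive square and positive degree on $F$. Let $1\le t\le5b+3$ and $D=L'+t\Lambda$. As $t+\epsilon<\tau_0$, the curve $C'_0$ lies in the negative parts of $D$ and of $D+\epsilon\Lambda$. Hence
\begin{gather*}
2\varphi(t)\le\vol(D+c\ell)\le\vol(D+\epsilon\Lambda+cC'_0)=v(t+\epsilon),\\
2\varphi(t)=2h^0(D+cC'_0)\ge\vol(D-cF)\ge v(t-\epsilon).
\end{gather*}
For $1\le t\le5b$, the convexity of $v$ now gives
\[
|v(t)-2\varphi(t)|\le v(t+\epsilon)-v(t-\epsilon)\le2\epsilon\,v(t+2)\le4\epsilon\,\varphi(t+3)=O(a),
\]
with a constant depending only on $\M$ and the $n_j$. By \eqref{second} with $h=1$, and by \eqref{Gsquare},
\[
\|\pi_{s+i}\Lambda\|^2=a^2F_{s+i}^2+O(a)\qquad\text{for }1\le i\le b.
\]
Since $1<F_{s+i}^2\le2$, Lemma \ref{finite} applies. As $a$ is large, the coefficient of $z^2$ in $f_{\Ng_{s+i}}$ must equal $F_{s+i}^2$. Now use \eqref{Fsquare}.
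\end{proof}

\begin{theorem}\label{rigid}
If $H_\psi$ is the Hilbert function of a geometric domain over $\kk$ for some $\psi\in\mathcal H$, then $\M$ has a realization over $\kk$.
\end{theorem}

\begin{proof}
We show that $L'_1,\ldots,L'_s$ is such a realization. For $0\le i\le b$, let $\V_i=\Ng_{s+i}\setminus\{C'_0,\ldots,C'_s\}$.

\noindent{\it Claim.} Every curve of $\V_b$ is contracted by $g$.

\noindent{\it Proof of the Claim.} Suppose that $C\in\V_b$ has $\ell\cdot C>0$. By (a), (b) and (c) we have $n\le r\,\ell\cdot C$. Let $C^*$ be the projection of $C$ orthogonal to $C'_0,\ldots,C'_s$. Then $F\cdot C^*\ge\ell\cdot C$ and $\|C^*\|^2\le n$. So $\|\pi_wF\|^2\ge1+\Psi(0)+1/r$. This contradicts Lemmas \ref{fine} and \ref{choice}$(iii)$.\hfill$\diamond$

The curves contracted by $g$, other than $C'_0$, lie in fibres and miss $C'_0$. They have square at least $-2$. Hence those over a given point $\xi\in\pr^2$ form a chain, which starts with the first exceptional curve over $\xi$ and consists of $(-2)$-curves followed by one $(-1)$-curve. Each section $C'_j$ meets this chain at most once.

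Let $B'_i$ be the $s\times s$ matrix with entries $\langle\pi_{\V_i}C'_j,\pi_{\V_i}C'_l\rangle$. For a connected component of $\V_i$, the inverse of the negative of the intersection matrix has entries $\min\{x,y\}-xy/h$. Here $h=\infty$ if the component ends with a $(-1)$-curve, and $h-1$ is its length otherwise. So $B'_i$ is a sum of chain matrices.

The matrix $Q-B'_i$ is the Gram matrix of the projections of $C'_1,\ldots,C'_s$ orthogonal to $\V_i$. It is therefore positive definite, and $\|\pi_{s+i}F\|^2=1+\Psi(B'_i)$. By Lemmas \ref{fine} and \ref{choice}$(iv)$, every entry of $B'_i-B_i$ has absolute value less than $1/10$. Note also that for $j\ne l$, only the curves over $L'_j\cap L'_l$ contribute to the $(j,l)$ entry of $B'_i$.

Suppose that $j,l,u\in T_i$ are distinct, and that the point $\xi=L'_j\cap L'_l$ is not on $L'_u$. For $x\in\{j,l,u\}$ put $y_x=(\pi_{\V_i}-\pi_{\V_{i-1}})C'_x$, and let $y_x^\xi$ be its part supported over $\xi$. The Gram matrix of the $y_x$ is a submatrix of $B'_i-B'_{i-1}$, so all its entries are within $1/5$ of $1$. Since $y_u^\xi=0$, we get $\|y_j^\xi\|^2\le\|y_j-y_u\|^2<4/5$, and likewise $\|y_l^\xi\|^2<4/5$. But $\langle y_j^\xi,y_l^\xi\rangle=\langle y_j,y_l\rangle>4/5$, a contradiction. So the lines indexed by $T_i$ are concurrent.

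Conversely, suppose that three lines $L'_j,L'_l,L'_u$ pass through $\xi$. At most one point of the first exceptional curve over $\xi$ is blown up. So two of the three sections, say $C'_j$ and $C'_l$, have the same intersection numbers with all curves over $\xi$. Then the $(j,u)$ and $(l,u)$ entries of $B'_i$ agree for every $i$, and so do those of $B_i$. Hence $\{j,u\}$ and $\{l,u\}$ lie in the same $T_i$. We have shown that the lines realize $\M$ over $\overline\kk$.

Because $\kk$ is perfect, $S$, $\Lambda$ and $\widetilde X$ are defined over $\kk$. The sets $\Ng_i$ are Galois invariant by the uniqueness of the Zariski decomposition, and so is the class $F\equiv(K+\Lambda)/a$. By Lemma \ref{lines}, each $C'_j$ is invariant. The unique member of $|\ell|$ containing $C'_1$ is then defined over $\kk$. So $g$ is defined over $\kk$, and so are the lines $L'_j$.
\end{proof}

\begin{theorem}\label{main}
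For every finite system $\Sigma$ of polynomial equations with integer coefficients there is a function $H:\mathbb N\to\mathbb N$ such that, for every infinite perfect field $\kk$, the following are equivalent:
\begin{enumerate}
\item[$(i)$] $\Sigma$ has a solution in $\kk$.
\item[$(ii)$] $H$ is the Hilbert function of a smooth geometrically irreducible projective curve over $\kk$.
\item[$(iii)$] $H$ is the Hilbert function of a standard graded geometric domain over $\kk$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\Sigma$ has no solution in any field, take $H=0$. Otherwise let $\M$ be given by Theorem \ref{mnev}, and take $H=H_{\psi_0}$. Corollary \ref{curves} gives $(i)\Rightarrow(ii)$, the implication $(ii)\Rightarrow(iii)$ is trivial, and Theorem \ref{rigid} gives $(iii)\Rightarrow(i)$.
\end{proof}

\section{Points in Uniform Position and Cohen-Macaulay Domains}

In this section we transfer Theorem \ref{main} to the other two problems by truncating the Hilbert function. We write $\Delta H(t)=H(t)-H(t-1)$, with $H(-1)=0$.

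\begin{proposition}\label{transfer}
Let $H$ be the Hilbert function of a projective curve over some field, let $n$ be large in terms of $H$, and set $\overline H=\min\{H,n\}$. Let $\kk$ be algebraically closed.
\begin{enumerate}
\item[$(i)$] If $H$ is the Hilbert function of a smooth irreducible curve over $\kk$, then $\overline H$ is the Hilbert function of a set of points in uniform position in the same projective space. Also, $\Delta\overline H$ is the $h$-vector of a standard graded Cohen-Macaulay domain over $\kk$ of any given dimension at least two.
\item[$(ii)$] Suppose that $\overline H$ is the Hilbert function of a set of points in uniform position over $\kk$, or that $\Delta\overline H$ is the $h$-vector of a standard graded Cohen-Macaulay domain over $\kk$. Then $H$ is the Hilbert function of a standard graded domain over $\kk$.
\end{enumerate}
\end{proposition}

\begin{proof}
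By the regularity theorem there is $t_0$ with the following property. For any scheme $X$ with the same Hilbert polynomial as $H$, and any $t\ge t_0$, the forms of degree $t$ surject onto $H^0(\Oo_X(t))$, and this space has dimension $H(t)$.

$(i)$ Let $X$ be the curve, let $A$ be its coordinate ring, and let $Z$ be a set of $n$ general points of $X$. Then $Z$ is in uniform position and $H_Z=\overline H$. Let $\mathfrak a=I_Z/I_X$. Since $n>t_0\deg X$, we have $\mathfrak a_t=H^0(\Oo_X(t)(-Z))$ for all $t$, and this vanishes for $t\le t_0$. In particular, $\mathfrak a$ has depth two.

As $n$ is large, there is a section $\sigma_1$ of $\Oo_X(-1)(Z)$ that vanishes at no point of $Z$. Let $\sigma_0$ be the section of $\Oo_X(Z)$ with divisor $Z$. Multiplication by $\sigma_0+z\sigma_1$ is a degree-preserving injection $\mathfrak a[z]\to A[z]$. Let $B$ be its cokernel. Since $\mathfrak a[z]$ has depth three and $A[z]$ has depth at least two, $B$ has depth at least two. Moreover $\Delta H_B=\overline H$. So $B$ is a two-dimensional Cohen-Macaulay ring with $h$-vector $\Delta\overline H$.

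Away from the vertex of the cone over $X$, the scheme $\operatorname{Proj}B$ is the graph of $z=-\sigma_0/\sigma_1$, which is integral. Since $B$ is unmixed, it is a domain. Adjoining variables gives the higher dimensions.

$(ii)$ For points, take $n>\beta(H)H(\beta(H))$ and apply Lemma \ref{truncate}.

Now let $B$ be a Cohen-Macaulay domain with $h$-vector $\Delta\overline H$. A domain of dimension at most one over $\kk$ has $h$-vector $(1)$, so $\dim B\ge2$. By Bertini's theorem we may assume that $\dim B=2$. Let $\psi(t)=\sum_{u\le t}H(u)$. For large $n$, the functions $H_B$ and $\psi$ agree up to degree $\max\{\beta(\psi),t_0\}$. By Lemma \ref{truncate}, $B$ is a quotient of a domain $B'$ with Hilbert function $\psi$, and the two rings agree in degrees at most $t_0$.

Let $z$ be a general linear form. The ring $A=B'/zB'$ has Hilbert function $H$ and defines an integral curve. By the choice of $t_0$, its finite length submodule $H^0_{\mathfrak m}(A)$ vanishes in degrees $t\ge t_0$. In degrees at most $t_0$, the ring $A$ agrees with $B/zB$, which has no socle. So $H^0_{\mathfrak m}(A)=0$, and $A$ is a domain.
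\end{proof}

Combining this with Theorem \ref{main} gives our second result.

\begin{theorem}\label{main2}
For every finite system $\Sigma$ of polynomial equations with integer coefficients there is an eventually constant function $\overline H$ such that, for every algebraically closed field $\kk$, the following are equivalent:
\begin{enumerate}
\item[$(i)$] $\Sigma$ has a solution in $\kk$.
\item[$(ii)$] $\overline H$ is the Hilbert function of a set of points in uniform position over $\kk$.
\item[$(iii)$] $\Delta\overline H$ is the $h$-vector of a standard graded Cohen-Macaulay domain over $\kk$.
\end{enumerate}
\end{theorem}

\section{Special Systems of Equations}

In this section we apply our theorems to particular systems $\Sigma$.

\begin{corollary}
Let $\Pi$ be a finite set of primes, or the complement of such a set in $\{0,2,3,5,\ldots\}$. There is a function that is the Hilbert function of a standard graded domain over an algebraically closed field $\kk$ if and only if $\operatorname{char}\kk\in\Pi$. The same holds for Hilbert functions of points in uniform position, and for $h$-vectors of Cohen-Macaulay domains.
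\end{corollary}

\begin{proof}
Let $n$ be the product of the finitely many primes involved. Use the equation $n=0$ in the first case, and $nx=1$ in the second.
\end{proof}

\begin{corollary}
For every prime $p$ there is a smooth irreducible curve in $\pr^5$ over $\overline{\mathbb F}_p$ whose Hilbert function is not that of any standard graded domain over an algebraically closed field of another characteristic. There is also a set of points in uniform position in $\pr^5$ over $\overline{\mathbb F}_p$ whose Hilbert function does not occur for points in uniform position in any other characteristic.
\end{corollary}

\begin{proof}
Let $\M$ correspond to the equation $p=0$. Apply the second statement of Corollary \ref{curves}, then Theorem \ref{rigid} and Proposition \ref{transfer}.
\end{proof}

Macaulay's theorem rests on the fact that every Hilbert function comes from a monomial ideal. The next example shows that domains have no comparable family of models, even in characteristic zero.

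\begin{example}
Let $f\in\mathbb Z[x]$ be irreducible of degree at least two, and let $H$ be attached to the equation $f=0$. Then $H$ is the Hilbert function of a smooth complex curve. However, every field of definition of a complex variety with Hilbert function $H$ contains a root of $f$. In particular, $H$ is not the Hilbert function of a toric ring, or of any geometric domain over $\mathbb Q$.
\end{example}

\begin{corollary}
An algorithm that decides whether a given rational function is the Hilbert series of a standard graded geometric domain over $\mathbb Q$ would solve Hilbert's tenth problem over $\mathbb Q$.
\end{corollary}

\begin{proof}
Given the series of a function $H$, one can compute a first order sentence about a field $\kk$ that expresses condition $(iii)$ of Theorem \ref{main}. Indeed, the persistence theorem bounds the degrees of the generators and reduces the Hilbert function to finitely many rank conditions. Primality over $\overline\kk$ is a computable condition on the coefficients, by \cite{Se} and quantifier elimination.

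Given $\Sigma$, list the consequences of the axioms for fields of characteristic zero until one of them asserts the equivalence of $(i)$ and $(iii)$ for some $H$. By Theorem \ref{main} and the completeness theorem, this process stops. Then apply the algorithm to $H$.
\end{proof}

\begin{remark}
A negative solution of Hilbert's tenth problem over $\mathbb Q$ has been announced in \cite{O}. If that result is granted, no such algorithm exists.
\end{remark}

\begin{remark}
Our examples of dependence on the characteristic need at least five projective dimensions. We do not know whether it occurs for curves or points in $\pr^3$ or $\pr^4$, or for the $h$-vectors of Gorenstein domains.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bad} L. B\u adescu, {\it Algebraic Surfaces}, Springer, 2001.

\bibitem{Bau} T. Bauer, A simple proof for the existence of Zariski decompositions on surfaces, J. Algebraic Geom. {\bf 18} (2009), 789--793.

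\bibitem{BKS} T. Bauer, A. K\"uronya, T. Szemberg, Zariski chambers, volumes, and stable base loci, J. Reine Angew. Math. {\bf 576} (2004), 209--233.

\bibitem{BGM} A. Bigatti, A.V. Geramita, J. Migliore, Geometric consequences of extremal behavior in a theorem of Macaulay, Trans. Amer. Math. Soc. {\bf 346} (1994), 203--235.

\bibitem{BH} W. Bruns, J. Herzog, {\it Cohen-Macaulay Rings}, revised edition, Cambridge University Press, 1998.

\bibitem{CHT} S. Cooper, B. Harbourne, Z. Teitler, Combinatorial bounds on Hilbert functions of fat points in projective space, J. Pure Appl. Algebra {\bf 215} (2011), 2165--2179.

\bibitem{U} Counterexamples to the unimodality conjecture for $h$-vectors of standard graded Gorenstein domains, preprint (2026), arXiv:2612.20699.

\bibitem{DS} L. van den Dries, K. Schmidt, Bounds in the theory of polynomial rings over fields. A nonstandard approach, Invent. Math. {\bf 76} (1984), 77--91.

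\bibitem{GMR} A.V. Geramita, P. Maroscia, L.G. Roberts, The Hilbert function of a reduced $k$-algebra, J. London Math. Soc. {\bf 28} (1983), 443--452.

\bibitem{GM} A.V. Geramita, J. Migliore, Hyperplane sections of a smooth curve in $\pr^3$, Comm. Algebra {\bf 17} (1989), 3129--3164.

\bibitem{GP} L. Gruson, C. Peskine, Genre des courbes de l'espace projectif, Lecture Notes in Math. {\bf 687}, Springer, 1978, 31--59.

\bibitem{GVT} E. Guardo, A. Van Tuyl, Fat points in $\pr^1\times\pr^1$ and their Hilbert functions, Canad. J. Math. {\bf 56} (2004), 716--741.

\bibitem{Ha} J. Harris, The genus of space curves, Math. Ann. {\bf 249} (1980), 191--204.

\bibitem{HE} J. Harris (with D. Eisenbud), {\it Curves in Projective Space}, Presses de l'Universit\'e de Montr\'eal, 1982.

\bibitem{Har} R. Hartshorne, Curves with high self-intersection on algebraic surfaces, Publ. Math. IH\'ES {\bf 36} (1969), 111--125.

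\bibitem{J} J.-P. Jouanolou, {\it Th\'eor\`emes de Bertini et Applications}, Birkh\"auser, 1983.

\bibitem{La} L. Lafforgue, {\it Chirurgie des Grassmanniennes}, CRM Monograph Series {\bf 19}, Amer. Math. Soc., 2003.

\bibitem{Ma} F.S. Macaulay, Some properties of enumeration in the theory of modular systems, Proc. London Math. Soc. {\bf 26} (1927), 531--555.

\bibitem{MR} R. Maggioni, A. Ragusa, The Hilbert function of generic plane sections of curves of $\pr^3$, Invent. Math. {\bf 91} (1988), 253--258.

\bibitem{Mi} J. Migliore, The geometry of Hilbert functions, arXiv:math/0502145.

\bibitem{Mn} N.E. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, Lecture Notes in Math. {\bf 1346}, Springer, 1988, 527--543.

\bibitem{Mo} S. Mori, Threefolds whose canonical bundles are not numerically effective, Ann. of Math. {\bf 116} (1982), 133--176.

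\bibitem{Mu} D. Mumford, Varieties defined by quadratic equations, in {\it Questions on Algebraic Varieties}, Cremonese, Rome, 1970, 29--100.

\bibitem{NR} G. Niesi, L. Robbiano, Disproving Hibi's conjecture with CoCoA or projective curves with bad Hilbert functions, arXiv:alg-geom/9202020.

\bibitem{O} OpenAI, Hilbert's tenth problem over the rational numbers, preprint (2026), github.com/openai/math.

\bibitem{RR} L.G. Roberts, M. Roitman, On Hilbert functions of reduced and of integral algebras, J. Pure Appl. Algebra {\bf 56} (1989), 85--104.

\bibitem{Se} A. Seidenberg, Constructions in algebra, Trans. Amer. Math. Soc. {\bf 197} (1974), 273--313.

\bibitem{St1} R.P. Stanley, Hilbert functions of graded algebras, Adv. Math. {\bf 28} (1978), 57--83.

\bibitem{St2} R.P. Stanley, On the Hilbert function of a graded Cohen-Macaulay domain, J. Pure Appl. Algebra {\bf 73} (1991), 307--314.

\bibitem{V} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, Invent. Math. {\bf 164} (2006), 569--590.

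\end{thebibliography}

\end{document}
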